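# Failure of the Morse–Sard property for smooth Hamilton–Jacobi equations: negative answers to two problems of Mather

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mather asked whether the quotient Aubry set of a $C^\infty$ Tonelli Lagrangian is totally disconnected. We show that the answer is no on every closed manifold of dimension $n\ge4$, and that the largest possible topological dimension of the quotient is exactly $\lfloor n/2\rfloor-1$. In particular, a viscosity solution of a smooth Tonelli Hamilton–Jacobi equation can have an interval of critical values. The same construction gives $C^\infty$ Riemannian metrics on $\mathbb T^n$, $n\ge4$, whose stable norm is not differentiable at a totally irrational class. This disproves Mather's differentiability conjecture. We also answer a question of Fathi on chain recurrence.

## 1. Introduction

### Background

Azagra, Ferrera and Gómez-Gil [AFG] proved a Morse–Sard theorem on $\mathbb R^n$ under one-sided control of order $n$. For lower semicontinuous $u:\mathbb R^2\to\mathbb R$ they showed that $u(\{0\in\partial_Pu\})$ is null, where $\partial_P$ is the proximal subdifferential. This extends a result from Rifford's work on Sard theorems for viscosity solutions [R].

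Viscosity solutions generally come with second-order control only, however smooth the equation is. In higher dimensions the question is therefore whether smoothness of the *equation* can replace smoothness of the *function*. This question underlies a well-known problem of Mather; see [FFR, S].

Let $L$ be an autonomous Tonelli Lagrangian on a closed connected $n$-manifold $M$, with Hamiltonian $H$ and critical value $c(L)$. Let $h_\tau(p,p')$ be the least action of a curve from $p$ to $p'$ in time $\tau$. Put
$$h=\liminf_{\tau\to\infty}\,(h_\tau+c(L)\tau),\qquad \mathcal A=\{p:h(p,p)=0\},\qquad \delta(p,p')=h(p,p')+h(p',p).$$
The set $\mathcal A$ is the projected Aubry set. The *Mather quotient* $\bar{\mathcal A}$ is the compact metric space obtained from $(\mathcal A,\delta)$ by identifying points at distance zero.

We use the following standard facts [FFR, §§1–2]. The function $h$ is continuous. It satisfies the triangle inequality, also when one summand is replaced by $h_\tau+c(L)\tau$. Each $h(p,\cdot)$ is a viscosity solution of $H(\cdot,du)=c(L)$. Finally,
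$$\delta(p,p')\le C\operatorname{dist}(p,p')^2\qquad(p\in\mathcal A,\ p'\in M).\tag{1.1}$$

**Mather's quotient problem** ([M04]; see [FFR, §1]). If $L$ is $C^\infty$, is $\bar{\mathcal A}$ totally disconnected?

The answer is yes for $n\le3$ [M03, FFR], for mechanical Lagrangians [S, FFR], and when the Aubry set consists of fixed points and periodic orbits [FFR]. It is also yes generically [BC]. The known counterexamples [BIK, M04] have finite smoothness. Mather's use potentials of class $C^{2n-3,1-\varepsilon}$ on $\mathbb T^n$, which is optimal for mechanical systems. Bernard [Be] records the belief that $\mathcal H^1(\bar{\mathcal A})=0$ may hold for every smooth Lagrangian.

**Mather's differentiability conjecture** (see [Ms, §1.3]). This conjecture asserts in particular that the minimal average action $\beta$ of a $C^\infty$ Lagrangian is differentiable at every completely irrational homology class.

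For a Riemannian metric, $\beta$ is half the square of the stable norm. The conjecture holds for twist maps [M90] and for metrics on $\mathbb T^2$ [Ba]. On $\mathbb T^n$, Burago, Ivanov and Kleiner [BIK] proved differentiability in one non-radial direction, and gave counterexamples of finite smoothness to full differentiability.

### Results

**Theorem A.** Let $M$ be a closed connected Riemannian manifold of dimension $n\ge4$, and let $1\le k\le\lfloor n/2\rfloor-1$. There are a $C^\infty$ vector field $X$ and a $C^\infty$ function $U\ge0$ such that the Mather quotient of
$$L(p,v)=\tfrac12\|v-X(p)\|^2+U(p)$$
is homeomorphic to $\mathbb T^k$. No $C^\infty$ Tonelli Lagrangian on $M$ has a Mather quotient of topological dimension greater than $\lfloor n/2\rfloor-1$.

The upper bound follows from the arguments of [FFR]. The examples are new. Together with the known case $n\le3$, they settle the quotient problem in every dimension.

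**Corollary.** For these Lagrangians, the equation $H(\cdot,du)=0$ has a viscosity solution $u$ such that $u(\mathcal A)$ is a nondegenerate interval, although $du(p)=0$ and $0\in\partial_Pu(p)$ for every $p\in\mathcal A$.

**Theorem B.** For every $n\ge4$ there is a $C^\infty$ Riemannian metric on $\mathbb T^n$ whose stable norm is not differentiable at some point with rationally independent coordinates. The subdifferential at that point has dimension at least $\lfloor n/2\rfloor-1$. There is also a time-periodic $C^\infty$ Tonelli Lagrangian on $\mathbb T^{n-1}$ whose $\beta$-function is not differentiable at a completely irrational class.

One motivation for the quotient problem is that $\mathcal H^1(\bar{\mathcal A})=0$ implies upper semicontinuity of the Aubry set [M04, Be]. A related question of Fathi [FFR, §1] asks whether the projected Aubry set of a Mañé Lagrangian $\frac12\|v-X\|^2$ equals the chain recurrent set of $X$. For smooth $X$ this is true when $n\le3$ [FFR].

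**Theorem C.**

1. For $n\ge4$, the Aubry set of a $C^\infty$ Tonelli Lagrangian on $\mathbb T^n$ is not upper semicontinuous with respect to $C^\infty$ convergence on compact sets.
2. For $n\ge5$, some $C^\infty$ vector field on a flat torus $\mathbb T^n$ has a chain recurrent point outside the projected Aubry set of its Mañé Lagrangian.

We do not decide the real-analytic case, the case $n=3$ of Theorem B, or the case $n=4$ of Theorem C(2).

### The method

We construct diffeomorphisms $F_1,F_2,\dots$ of $\mathbb R^{2k+1}$. A fixed iterate of $F_j$ simulates $F_{j+1}$ simultaneously in all cells of a $Q\times q_j\times\dots\times q_j$ grid. Here $Q$ is fixed and $q_j\to\infty$.

Each $F_j$ is determined by one function of the first coordinate. Simulation multiplies the frequency of this function by a constant and divides its amplitude by about $q_j$. This is why $F_1$ is $C^\infty$.

The cell addresses store $k$ counters, each with $Bq_j^2$ values, where $B$ is a large constant. Passing from level $j$ to level $j+1$ multiplies squared errors by at most $C_0q_j^2$, with $C_0$ independent of $B$. For large $B$, the numbers whose digits are these counters therefore cannot be changed at zero cost.

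The digit function goes back to Whitney [W]. Hierarchical simulation is familiar from computability theory [Ho, DRS], and Turaev [T] used compositions of Hénon-like maps in renormalization. We borrow these ideas but use no results from those papers.

## 2. Shears

Fix integers $r\ge k\ge1$ and put $d=2k+1$. We write $|\cdot|$ for the maximum norm. A constant is *absolute* if it depends only on $k$ and $r$.

A *shear*, written $x_{a'}\mathrel{+}=\varphi(x_a)$ with $a\ne a'$, adds $\varphi(x_a)$ to the coordinate $x_{a'}$ of $x\in\mathbb R^d$. Define
$$H_\varphi(x)=(x_d+\varphi(x_1),\,x_1,\dots,x_{d-1}),\qquad P=H_0 .$$
Then $P^{d-1}H_\varphi$ is the shear $x_d\mathrel{+}=\varphi(x_1)$. For $\varphi=\pm\mathrm{id}$, its conjugates by powers of $P$ generate $SL_d(\mathbb Z)$, because their commutators give all elementary matrices. Every shear is conjugate to $x_d\mathrel{+}=\varphi(x_1)$ by a signed permutation matrix in $SL_d(\mathbb Z)$. Hence
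$$\big(x_{a'}\mathrel{+}=\varphi(x_a)\big)=A'H_\varphi A,\tag{2.1}$$
where $A,A'$ are words in the linear maps $H_0,H_{\pm\mathrm{id}}$ that depend only on $a,a'$.

Since $d$ is odd, $P\in SL_d(\mathbb Z)$. Fix a factorization of $P$ into elementary matrices $y_{a'}\mathrel{+}=\pm y_a$.

Let $K_1,\dots,K_d\subset[-1,1]$ be finite unions of compact intervals with gaps at least $\varepsilon\in(0,1]$. A *block* is a product $E^1\times\dots\times E^d$ in which each $E^a$ is a possibly empty union of components of $K_a$.

**Lemma 1.** Let $E_1,\dots,E_p$ be disjoint blocks whose translates $E_l+v_l$, with $|v_l|\le2$, are also disjoint blocks. There is a sequence of smooth shears with the following properties.

* Each shear acts as a translation on the current image of each $E_l$.
* The first $(2d-1)p$ shears translate $E_l$ by $4le_1$. The whole sequence translates it by $v_l$.
* The number of shears and their pairs $(a,a')$ depend only on $d$ and $p$. Their functions satisfy $\|\varphi\|_{C^m}\le C(m,p)\varepsilon^{-m}$ for all $m\ge0$.

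*Proof.* For $E_l=E^1\times\dots\times E^d$, apply in order:

1. $x_2\mathrel{+}=4\cdot1_{E^1}(x_1)$;
2. $x_{a+1}\mathrel{+}=4\cdot1_{E^a+4}(x_a)$, for $a=2,\dots,d-1$;
3. $x_1\mathrel{+}=4l\cdot1_{E^d+4}(x_d)$;
4. the inverses of the shears in step 2, in reverse order;
5. $x_2\mathrel{+}=-4\cdot1_{E^1\cup(E^1+4l)}(x_1)$.

The composition translates $E_l$ by $4le_1$. It fixes the rest of $\prod K_a$, and it fixes $\prod K_a+4l'e_1$ for $l'\ne0,l$. Do this for $l=1,\dots,p$.

Now $x_1$ determines $l$. Using shears that read $x_1$, add $v_{l,a}$ to $x_a$ for $a\ge2$, and add a further $4l$ to $x_2$. Reading $l$ from $x_2$, add $v_{l,1}$ to $x_1$. Reading $l$ from $x_1$, subtract $4l$ from $x_2$. Finally, run the first stage backwards for the blocks $E_l+v_l$.

Each function used needs to be prescribed only on $K_a+4\mathbb Z$ or on $[-1,1]+4\mathbb Z$. There it is locally constant and bounded by $4p+2$. Smooth interpolation across the gaps gives the estimates. ∎

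## 3. The maps $F_j$

### Counters

Let $B\ge2$ be an integer, to be chosen in §4. Put
$$Q=B^r,\qquad q_j=Q+j\quad(j\ge1).$$
At level $j$ we write $q=q_j$, $Q_1=Q$ and $Q_2=\dots=Q_d=q$. Define $N_j\in\mathbb N^r$ by
$$N_j^i=Bq^2\quad(i\le k),\qquad N_j^i=B\quad(i>k).$$
Products and quotients of vectors are taken componentwise.

A *counter* is a vector $\nu\in\mathbb Z^r$ with $0\le\nu^i<N_j^i$. Write $\nu^i$ with three digits, of bases $B,q,q$, if $i\le k$, and with one digit of base $B$ otherwise. Combine the $r$ digits of base $B$ into one integer $\hat\nu_1\in[0,Q)$. Call the $2k$ digits of base $q$ by the names $\hat\nu_2,\dots,\hat\nu_d$. Then $\nu\mapsto\hat\nu$ is a bijection onto $\prod_a\{0,\dots,Q_a-1\}$.

A *signal* is a vector $\sigma\in\{-1,0,1\}^r$. Define a counter $\nu\oplus\sigma$ and a signal $\kappa(\nu,\sigma)$, the *carry*, by
$$\nu+\sigma=(\nu\oplus\sigma)+N_j\,\kappa(\nu,\sigma).$$

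The *type* of $(\nu,\sigma)$ consists of $\sigma$ and, for each $i$, the number of digits of $\nu^i$ that wrap around in this addition. Number the conceivable types $l=1,\dots,12^r$, independently of $B$ and $j$. The type $l$ determines the signal $\sigma_l$, the carry $\kappa_l$, and the vector $\widehat{\nu\oplus\sigma}-\hat\nu$. For types that never occur, take the last two to be zero. The set of $\hat\nu$ for which $(\nu,\sigma_l)$ has type $l$ is a product set, since it is defined by conditions on individual digits.

### A program of shears

Suppose temporarily that we are given:

* a number $R\ge1$;
* a finite union $W\subset[-R+1,R-1]$ of compact intervals with gaps at least $2$, whose closed $\rho$-neighbourhood we denote by $W^\rho$;
* a signal-valued function $s_{j+1}$ on $\mathbb R$, constant on the components of $W^{1/2}$;
* a smooth function $\Phi_{j+1}$ on $\mathbb R$ with $|\Phi_{j+1}|\le R$.

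Here $\rho$ will be one of $0,\frac14,\frac13,\frac12$; the notation $W^d$ means the Cartesian power.

Let $G$ be a large absolute multiple of $R$, such that all partial products in the factorization of $P$ map $[-3R,3R]^d$ into $[-G/4,G/4]^d$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-G/4,G/4]$, and supported in $[-G/3,G/3]$. Define
$$\iota_\nu(y)=\Big(\frac{G\hat\nu_a+y_a}{GQ_a}\Big)_{a=1}^d,\qquad
(\mathcal S_af)(w)=\sum_{\mu=0}^{Q_a-1}(\chi f)(GQ_aw-G\mu).$$
The *cells* $\iota_\nu(\{|y|<G/2\})$ are disjoint subsets of $[-1,1]^d$. Each function $\mathcal S_af$ is supported in $[-1,1]$. The operator $\mathcal S=\mathcal S_1$ does not depend on $j$.

The *program* of level $j$ consists of three stages.

1. Apply $x_d\mathrel{+}=(Gq)^{-1}(\mathcal S\Phi_{j+1})(x_1)$. In cell coordinates this is $y_d\mathrel{+}=\Phi_{j+1}(y_1)$ for $|y|\le G/4$.
2. Apply Lemma 1, with $\varepsilon=1/(Gq)$, to the blocks
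$$E_l=\bigcup_{\nu:\ (\nu,\sigma_l)\text{ has type }l}\iota_\nu\Big(\{w\in W^{1/2}:s_{j+1}(w)=\sigma_l\}\times[-3R,3R]^{d-1}\Big)$$
and the translations $\iota_\nu(y)\mapsto\iota_{\nu\oplus\sigma_l}(y)$. The translated blocks are disjoint because $\nu\mapsto\nu\oplus\sigma$ is a bijection.
3. For each factor $y_{a'}\mathrel{+}=\pm y_a$ of $P$, apply $x_{a'}\mathrel{+}=\pm(GQ_{a'})^{-1}(\mathcal S_a\mathrm{id})(x_a)$. Together these send $\iota_\nu(y)$ to $\iota_\nu(Py)$ for $|y|\le3R$.

Write the first shear as $P^{d-1}H_\varphi$, expand the others by (2.1), and append $d$ copies of $P$. The program becomes a word
$$H_{\varphi_{T-1}}\circ\dots\circ H_{\varphi_0}.$$
Only $\varphi_0$ involves $\Phi_{j+1}$. Let $t_*$ be the number of letters after which Lemma 1 has translated each $E_l$ by $4le_1$. Then $T\ge2d$ and $0<t_*\le T-d$.

All the shear functions have an absolute bound. So there is an absolute $R_0\ge4\cdot12^r+2$ such that every partial composition of the word maps $[-1,1]^d$ into $[-R_0,R_0]^d$, and $|\varphi_t|\le3R_0$ on $[-3R_0,3R_0]$.

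**The numbers $T,t_*,R_0$ do not depend on $B$, on $j$, or on the temporary data.** We can therefore use them to define those data.

### Encoding the program in one function

Put $b_t=100R_0(2^t-1)$ for $0\le t<T$, and read the index $t$ modulo $T$. *Slot $t$* is the interval $b_t+[-2R_0,2R_0]$. Set
$$R=200R_02^T,\qquad W=\bigcup_{t\ne t_*}\big(b_t+[-R_0,R_0]\big)\ \cup\ \bigcup_l\big(b_{t_*}+4l+[-1,1]\big).$$
Thus $R$, $W$ and $G$ are absolute.

The free parameters of the construction are two sequences of signals $c_j,c_j'$. Define
$$s_j=\begin{cases}\kappa_l&\text{on }b_{t_*}+4l+[-\frac32,\frac32],\\ c_j&\text{on slot }T-2,\\ c_j'&\text{on slot }T-1,\\ 0&\text{elsewhere.}\end{cases}$$

Let $\psi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-2R_0,2R_0]$, and supported in $[-3R_0,3R_0]$. We require
$$\Phi_j(w)=\sum_{t=0}^{T-1}\psi(w-b_t)\big(b_{t+1}-b_{t+1-d}+\varphi_t(w-b_t)\big).$$
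Let $\Phi_j^0$ be the same sum with $\varphi_0$ replaced by zero. The requirement is then
$$\Phi_j=\Phi_j^0+(Gq_j)^{-1}\mathcal S\Phi_{j+1}.\tag{3.1}$$
We have $|\Phi_j^0|\le R/2$ and $\|\Phi_j^0\|_{C^m}\le C_mq_j^m$.

We also need a penalty for leaving the cells. Let $Z_j^\rho$ consist of those $w\in W^\rho$ with the following property: if $w$ lies in slot $1-a$ for some $1\le a\le d$, then
$$GQ_a(w-b_{1-a})\in G\{0,\dots,Q_a-1\}+W^\rho .$$
Choose a smooth $V_j^0:\mathbb R\to[0,1]$ with zero set $Z_j^0$, equal to $1$ outside $Z_j^{1/4}$, and satisfying $\|V_j^0\|_{C^m}\le C_mq_j^m$. Choose it independently of the parameters $c_j,c_j'$. We require
$$V_j=V_j^0+q_j^{-1/2}\mathcal SV_{j+1}.\tag{3.2}$$

Define $\Phi_j$ and $V_j$ by the series obtained by iterating (3.1) and (3.2). The operator $\mathcal S$ is bounded in each $C^m$ norm. Hence the $i$-th term of either series has $C^m$ norm at most
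$$\frac{C(m,B)^{i+1}\,q_{j+i}^m}{(q_jq_{j+1}\cdots q_{j+i-1})^{1/2}}.\tag{3.3}$$
The denominator is at least $\sqrt{i!}$. So **$\Phi_j$ and $V_j$ are $C^\infty$**. Moreover $V_j\ge V_j^0\ge0$. Since $\mathcal S$ does not increase the supremum norm, $|\Phi_j|\le R$, as was assumed.

Put $F_j=H_{\Phi_j}$. For $x\in\mathbb R^d$ write $s_j(x)=s_j(x_1)$ and $V_j(x)=V_j(x_1)$. Put
$$\mathbf b_t=(b_t,b_{t-1},\dots,b_{t+1-d}),\qquad I_\nu(y)=\mathbf b_0+\iota_\nu(y).$$
By construction,
$$F_j(\mathbf b_t+z)=\mathbf b_{t+1}+H_{\varphi_t}(z)\qquad(|z_1|\le2R_0).\tag{3.4}$$

**Lemma 2.** Let $y\in W^d$, $\sigma=s_{j+1}(y)$ and $x=I_\nu(y)$. Then
$$F_j^Tx=I_{\nu\oplus\sigma}(F_{j+1}y),\qquad \sum_{t=0}^{T-1}s_j(F_j^tx)=\kappa(\nu,\sigma)+c_j+c_j'.$$
Moreover $V_j(x)=q_j^{-1/2}V_{j+1}(y)$, and $V_j(F_j^tx)=0$ for $0<t<T$.

*Proof.* By (3.4), $T$ iterations execute the program. This gives the first identity. At time $t_*$ the first coordinate lies in $b_{t_*}+4l+[-1,1]$, where $l$ is the type of $(\nu,\sigma)$. This gives the second.

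At the times $0,\dots,T-1$ the first coordinate lies in $W$. The additional condition defining $Z_j^0$ holds at time $0$ because $y_1\in W$. It holds at time $T+1-a$, for $2\le a\le d$, because $(F_{j+1}y)_a=y_{a-1}\in W$. Thus $V_j^0$ vanishes at all these times. The other term of (3.2) is supported in slot $0$ and has the stated value at $x$. ∎

## 4. The main inequality

A *chain* is a sequence $\xi=(x^m)$ in $\mathbb R^d$ indexed by an interval of integers. At level $j$, the step from $x^m$ to $x^{m+1}$ has cost
$$|x^{m+1}-F_jx^m|^2+V_j(x^m)^4 .$$
Let $\operatorname{cost}_j(\xi)$ be the total cost. Let $(\alpha_j)$ be the unique bounded sequence in $\mathbb R^r$ satisfying
$$T\alpha_j=c_j+c_j'+\alpha_{j+1}/N_j.\tag{4.1}$$
Then $|\alpha_j|\le1$. For a finite chain, put
$$S_j(\xi)=\sum_{\text{steps}}\big(s_j(x^m)-\alpha_j\big).$$

**Lemma 3 (renormalization).** There are absolute constants $\eta,C_0>0$ with the following property. Suppose that $\xi$ has at least $5T$ steps, each of cost at most $\eta q_j^{-2}$. After deleting at most $2T$ steps at each finite end and shifting the index, $\xi$ is a union of *rounds* $[mT,(m+1)T]$, and:

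1. $x^{mT}=I_{\nu_m}(y^m)$ with $y^m\in(W^{1/3})^d$, and $\nu_{m+1}=\nu_m\oplus s_{j+1}(y^m)$;
2. the chain $\xi'=(y^m)$ satisfies $\operatorname{cost}_{j+1}(\xi')\le C_0q_j^2\operatorname{cost}_j(\xi)$;
3. if the trimmed chain $\xi$ is finite, then
$$S_j(\xi)=\big(\nu_{\rm first}-\nu_{\rm last}+S_{j+1}(\xi')\big)/N_j.\tag{4.2}$$

*Proof.* All implied constants are absolute, and $\eta<1$ will be small.

*The slots are visited in order.* Put $w_m=x_1^m$. At the start of each step $V_j(w_m)<1$. So $w_m\in Z_j^{1/4}$, and $w_m$ lies in some slot $t(m)$. Away from the ends of the chain, the form of $F_j$ gives
$$x_a^m=w_{m+1-a}+O(\sqrt\eta/q),\qquad w_{m+1}=w_{m+1-d}+\Phi_j(w_m)+O(\sqrt\eta/q).\tag{4.3}$$
The second relation shows that
$$b_{t(m+1)}-b_{t(m+1-d)}\quad\text{and}\quad b_{t(m)+1}-b_{t(m)+1-d}$$
differ by less than $100R_0$. Both are multiples of $100R_0$, so they are equal. The second is nonzero, and a nonzero difference of two powers of $2$ determines both powers. Hence $t(m+1)=t(m)+1$.

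Trim the chain so that it starts and ends in slot $0$, deleting at least $2d-2$ initial steps and at least one final step. The definition of $Z_j^{1/4}$ and the first relation in (4.3) give $x^{mT}=I_{\nu_m}(y^m)$ with $y^m\in(W^{1/3})^d$.

*One round.* Take the round $m=0$. Let $\varepsilon\le\sqrt\eta/q$ be the largest of its errors $|x^{t+1}-F_jx^t|$. By (3.4), the points $x^t-\mathbf b_t$ follow the word of the program with these errors.

Move each error through the fixed linear words in (2.1). The round then executes the shears of the program with errors $O(\varepsilon)$ between consecutive shears and at the end. There is no error before the first shear. In cell coordinates each error is $O(q\varepsilon)=O(\sqrt\eta)$, because $Q_a\le q$ for all $a$.

Stage 1 replaces $y^0$ by
$$\tilde y=y^0+\Phi_{j+1}(y_1^0)e_d\in W^{1/3}\times[-2R,2R]^{d-1}.$$
Let $\sigma=s_{j+1}(y^0)$, and let $l$ be the type of $(\nu_0,\sigma)$. The map $\iota_{\nu_0}$ sends the $\frac16$-neighbourhood of $\tilde y$ into $E_l$. Every shear of stage 2 is a translation on the current image of $E_l$. For small $\eta$, induction shows that the perturbed point stays in these images and that the errors simply add. In particular, the signal at time $t_*$ is $\kappa_l$.

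Stage 3 acts on cell coordinates by a fixed list of elementary matrices, so it multiplies the errors by an absolute constant. Therefore
$$x^T=I_{\nu_0\oplus\sigma}\big(F_{j+1}y^0+O(q\varepsilon)\big).$$
The cells are disjoint. Hence $\nu_1=\nu_0\oplus\sigma$ and $|y^1-F_{j+1}y^0|=O(q\varepsilon)$. Also, (3.2) gives $V_{j+1}(y^0)^4\le q^2V_j(x^0)^4$. This proves (1) and (2).

By (4.1), the contribution of this round to $S_j$ is
$$\kappa_l+c_j+c_j'-T\alpha_j=(\nu_0-\nu_1+\sigma-\alpha_{j+1})/N_j .$$
Summing over the rounds proves (3). ∎

The constant $C_0$ does not depend on $B$. **From now on, fix $B\ge\max(2,4C_0)$.**

**Proposition 4.** Put $C_1=(20T+2)/\eta$. For every $j$, every finite chain $\xi$ and every $i\le k$,
$$|S_j^i(\xi)|\le20T+C_1q_j^2\operatorname{cost}_j(\xi).$$

*Proof.* We use induction on the number of steps, for all $j$ simultaneously. Each step contributes at most $2$ to $|S_j^i|$. This settles chains with fewer than $5T$ steps.

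Suppose that some step costs more than $\eta q_j^{-2}$. Apply the inductive hypothesis to the chains before and after that step. The additional $20T+2$ is at most $C_1q_j^2$ times the cost of the step, so the inequality follows.

Otherwise Lemma 3 applies, and $\xi'$ has fewer steps than $\xi$. The deleted steps contribute at most $8T$. Since $N_j^i=Bq_j^2$ and $q_{j+1}\le2q_j$,
$$|S_j^i(\xi)|\le8T+1+\frac{20T+C_1q_{j+1}^2\,C_0q_j^2\operatorname{cost}_j(\xi)}{Bq_j^2}\le20T+C_1q_j^2\operatorname{cost}_j(\xi).\qquad∎$$

## 5. The invariant sets

Let
$$\Lambda_j=\{x:V_j(F_j^mx)=0\text{ for all }m\in\mathbb Z\}.$$
This is a compact invariant subset of $W^d$, since every coordinate of $x$ is the first coordinate of a point of its orbit.

**Lemma 5.** Each $\Lambda_j$ is nonempty, and
$$\Lambda_j=\bigsqcup_{0\le t<T}\ \bigsqcup_\nu F_j^tI_\nu(\Lambda_{j+1}).$$
There are continuous functions $u_j:\Lambda_j\to\mathbb R^r$, bounded uniformly in $j$, such that
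$$s_j-\alpha_j=u_j-u_j\circ F_j,\qquad u_j(I_\nu y)=\frac{\nu+u_{j+1}(y)}{N_j}.\tag{5.1}$$

*Proof.* Let $\lambda_j$ be the supremum of the numbers of points in orbit segments of $F_j$ contained in $W^d\cap\{V_j=0\}$. Lemma 2 gives $\lambda_j\ge1$ and $\lambda_j\ge T\lambda_{j+1}$. Hence $\lambda_j=\infty$, and compactness gives $\Lambda_j\ne\emptyset$.

In the decomposition, the inclusion $\supset$ follows from Lemma 2 and the bijectivity of $\nu\mapsto\nu\oplus\sigma$. The inclusion $\subset$ follows from Lemma 3 applied to a full orbit. The pieces are distinguished by their slots and cells.

For $y\in\Lambda_{j+1}$ and $0\le t<T$, require
$$u_j(F_j^tI_\nu y)=\frac{\nu+u_{j+1}(y)}{N_j}-\sum_{0\le m<t}\big(s_j(F_j^mI_\nu y)-\alpha_j\big).$$
The right side defines a contraction on uniformly bounded sequences of continuous functions. Let $(u_j)$ be its fixed point. It satisfies the second identity in (5.1).

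Put $D_j=s_j-\alpha_j-u_j+u_j\circ F_j$. This function vanishes on the pieces with $t<T-1$. Lemma 2 and (4.1) give $D_j(F_j^{T-1}I_\nu y)=D_{j+1}(y)/N_j$. Since the $D_j$ are uniformly bounded, they all vanish. ∎

**Proposition 6.** Take $r=k$, $c_j=-\mathbf 1$ and $c_j'=\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. Then $f=u_1\bmod\mathbb Z^k$ is a continuous $F_1$-invariant map from $\Lambda_1$ onto $\mathbb T^k$. Moreover:

1. If $f(x)=f(x')$, then the orbit closures of $x$ and $x'$ intersect.
2. If there are chains of arbitrarily small $\operatorname{cost}_1$ from the orbit of $x\in\Lambda_1$ to the orbit of $x'\in\Lambda_1$, then $f(x)=f(x')$.

*Proof.* Here $\alpha_j=0$, so invariance follows from (5.1). All components of $N_j$ are equal. We regard $N_j$ as a number and put $\Pi_j=N_1\cdots N_j$, with $\Pi_0=1$.

For $\epsilon\in\{0,1\}$, consider $F_j^{-\epsilon}I_\nu:\Lambda_{j+1}\to\Lambda_j$. Since $\varphi_{T-1}=0$, we have $F_j^{-1}I_\nu(y)=\mathbf b_{-1}+P^{-1}\iota_\nu(y)$. So both maps contract distances by a factor at most $1/2$. By (5.1),
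$$u_j(F_j^{-\epsilon}I_\nu y)=\epsilon\mathbf 1+\frac{\nu+u_{j+1}(y)}{N_j}.$$
Given sequences $\boldsymbol\epsilon=(\epsilon_j)$ and $\boldsymbol\nu=(\nu_j)$, the nested compact sets
$$F_1^{-\epsilon_1}I_{\nu_1}\cdots F_m^{-\epsilon_m}I_{\nu_m}(\Lambda_{m+1})\tag{5.2}$$
shrink to a point $x(\boldsymbol\epsilon,\boldsymbol\nu)$. At this point,
$$u_1=\mathbf 1\sum_{j\ge1}\frac{\epsilon_j}{\Pi_{j-1}}+\sum_{j\ge1}\frac{\nu_j}{\Pi_j}.\tag{5.3}$$
The last sum takes every value in $[0,1]^k$. Thus $f$ is onto.

*Proof of (1).* Let $\theta=f(x)$. The scalar sum in (5.3) takes uncountably many values. Choose $\boldsymbol\epsilon$ so that every coordinate of $\theta-\mathbf 1\sum\epsilon_j/\Pi_{j-1}$ is irrational. Irrational numbers have unique mixed-radix expansions. Hence exactly one of the points $x(\boldsymbol\epsilon,\boldsymbol\nu)$ lies in $f^{-1}(\theta)$.

By Lemma 2, for every $y'$ in the orbit of $y\in\Lambda_{j+1}$, the orbit of $I_\nu y$ contains a point $I_{\nu'}y'$. By induction, every orbit in $\Lambda_1$ meets the set (5.2), for each $m$ and some $\nu_1,\dots,\nu_m$. By compactness, every orbit closure contains a point $x(\boldsymbol\epsilon,\boldsymbol\nu)$. All orbit closures in $f^{-1}(\theta)$ therefore share a point.

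*Proof of (2).* Extend the given chain by orbits to a bi-infinite chain $\xi$ of the same cost. For any chain whose two tails are half-orbits in $\Lambda_j$, put
$$\Delta_j(\xi)=S_j(\xi|_{[m,m']})+u_j(x^{m'})-u_j(x^m)\qquad(m\ll0\ll m').$$
By (5.1), this does not depend on $m,m'$. For our chain, $\Delta_1(\xi)\equiv f(x')-f(x)\pmod{\mathbb Z^k}$.

Fix $J$. If the cost is small enough, Lemma 3 can be applied $J-1$ times, and the resulting chain $\xi_J$ satisfies $C_1q_J^2\operatorname{cost}_J(\xi_J)\le1$. At each level the tails are half-orbits in the corresponding $\Lambda_j$. Equations (4.2) and (5.1) give
$$\Delta_1(\xi)=\Delta_J(\xi_J)/\Pi_{J-1}.$$
By Proposition 4, $|\Delta_J(\xi_J)|\le20T+1+2\sup_j\|u_j\|_\infty$. Letting $J\to\infty$ proves (2). ∎

## 6. From maps to flows

Let $n\ge d+1$. Put $\Sigma=\mathbb R^{n-1}/\Omega\mathbb Z^{n-1}$, with $\Omega$ large and with coordinates $(x,z)\in\mathbb R^d\times\mathbb R^{n-1-d}$. Let
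$$\mathcal O=(W^{1/2})^d\times\{|z|\le1\}.$$

The map $F_1$ is isotopic to the identity: use first the shears $x_d\mathrel{+}=\tau\Phi_1(x_1)$, then a path in $SO(d)$ ending at $P$. Cut off the generating vector field inside a large closed ball $\mathbb B\subset\Sigma$, and reparametrize time. We obtain a smooth vector field
$$X=\partial_t+Y(t,\cdot)\quad\text{on }\Sigma\times\mathbb R/\mathbb Z\cong\mathbb T^n .$$
Here $Y=0$ for $|t|\le1/3$, and the return map to $\{t=0\}$ equals $(x,z)\mapsto(F_1x,z)$ on $\mathcal O$.

Choose a smooth function $\Theta_0$ on $\Sigma$ which equals $\sum_aV_1(x_a)+\sum_az_a^2$ on $\mathcal O$ and is positive elsewhere. Put $\Theta=\psi_0(t)\Theta_0$, where $\psi_0\ge0$ is smooth, equals $1$ for $|t|\le1/4$, and is supported in $|t|\le1/3$. The union $\hat\Lambda$ of the full $X$-orbits on which $\Theta$ vanishes is exactly the suspension of $\Lambda_1\times\{0\}$.

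We need two variants.

**On an arbitrary manifold.** Keep $X$ and $\Theta$ on the invariant solid torus $\mathbb B\times\mathbb R/\mathbb Z$. Embed this solid torus in a chart of $M$. Extend $X$ and $\Theta$ smoothly, with $\Theta>0$ outside it. The set $\hat\Lambda$ is unchanged.

**With winding.** If $r=n-1$, we can arrange that the lifted return map on $\mathcal O$ is
$$(x,z)\mapsto(F_1x,z)+\Omega\,s_1(x).\tag{6.1}$$
To do so, precede the isotopy by the following shears of $\Sigma$, each of which is the time-one map of a smooth vector field. Add $4Rl$ to $x_2$ when $x_1$ lies in the $l$-th component of $W^{1/2}$. For large $\Omega$, the index $l$, and hence $s_1$, can now be read from either $x_1$ or $x_2$ modulo $\Omega$. Add $\Omega s_1^a$ to the $a$-th coordinate for each $a$, reading $x_2$ if $a=1$ and $x_1$ otherwise. Then undo the first shear.

For an absolutely continuous curve $\gamma$ on $[0,N]$, with $N\in\mathbb N$, define
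$$\mathcal E_i(\gamma)=\int_i^{i+1}\|\dot\gamma-X\|^2+\Big(\int_i^{i+1}\Theta(\gamma)\Big)^4,\qquad \mathcal E(\gamma)=\sum_{i=0}^{N-1}\mathcal E_i(\gamma).$$
Jensen's inequality gives
$$\mathcal E(\gamma)\le\int_0^N\big(\|\dot\gamma-X\|^2+\Theta(\gamma)^4\big).\tag{6.2}$$
The next lemma holds in all these settings. It remains true if $\Theta_0$ is increased.

**Lemma 7.** There are $\eta_1,C>0$ with the following property. Suppose that $N\ge10$ and $\mathcal E_i(\gamma)\le\eta_1$ for all $i$. Lift $t\circ\gamma$ to $\mathbb R$. For each integer $m$ that it attains on $[0,N-1]$, choose a time $\rho_m\in[0,N-1]$ at which it equals $m$. Then $|\rho_{m+1}-\rho_m-1|\le1/100$, and there are times $\tau_m\in[\rho_m,\rho_m+\frac18]$ such that the $\Sigma$-components $(x^m,z^m)$ of $\gamma(\tau_m)$ lie in $\mathcal O$ and
$$\operatorname{cost}_1\big((x^m)\big)\le C\,\mathcal E(\gamma).$$
As $\max_i\mathcal E_i\to0$, the distances from $(x^m,z^m)$ to $\{\Theta_0=0\}$ and to the $\Sigma$-component of $\gamma(\rho_m)$ tend uniformly to zero.

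*Proof.* By Gronwall's inequality and compactness, as $\max_i\mathcal E_i\to0$ every piece $\gamma|_{[i,i+10]}$ becomes uniformly close to an orbit segment on which $\Theta=0$. Such a segment has $\dot t=1$. Around each integer value of $t$ that it attains or closely approaches, its $\Sigma$-component is stationary in $\{\Theta_0=0\}\subset W^d\times\{0\}$. This proves all assertions except the cost bound, for any choice of the $\tau_m$.

Choose $\tau_m$ to minimize $\Theta\circ\gamma$ on $[\rho_m,\rho_m+\frac18]$. Then
$$V_1(x^m)\le\Theta(\gamma(\tau_m))\le8\int_{\rho_m}^{\rho_m+1/8}\Theta(\gamma).$$
Flow from $\gamma(\tau_m)$ for time $\tau_{m+1}-\tau_m\le2$. The endpoint has $t$ within $1/3$ of $m+1$, so its $x$-coordinate is $F_1x^m$. The Gronwall and Cauchy–Schwarz inequalities give
$$|x^{m+1}-F_1x^m|^2\le C\int_{\tau_m}^{\tau_{m+1}}\|\dot\gamma-X\|^2 .$$
Sum this estimate and the fourth power of the preceding one over $m$. ∎

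Now put
$$L=\tfrac12\|v-X\|^2+\Theta^4.\tag{6.3}$$
Since $L\ge0$ and orbits in $\hat\Lambda$ have zero action, $c(L)=0$ and $h\ge0$. Every recurrent point of $\hat\Lambda$ belongs to $\mathcal A$, because its long near-returns can be closed with arbitrarily small action.

## 7. Proofs of the theorems

### Proof of Theorem A

We have $n\ge2k+2=d+1$. Use the parameters of Proposition 6 and the Lagrangian (6.3) on $M$. Extend $f$ to a continuous function on $\hat\Lambda$ invariant under the flow $\phi_\tau$ of $X$.

Let $p\in\mathcal A$. Take loops at $p$ whose durations tend to infinity and whose actions tend to zero. Extended periodically, they converge locally uniformly to the orbit of $p$, by Gronwall's inequality. So $\Theta$ vanishes on this orbit, and $\mathcal A\subset\hat\Lambda$.

Cutting these loops at a fixed time $\tau$, and using the triangle inequalities and continuity of $h$, gives
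$$h(p,\phi_\tau p)=h(\phi_\tau p,p)=0\qquad(\tau\in\mathbb R).$$
Thus $\delta(p,\cdot)$ vanishes on the orbit closure of $p$.

If $p,p'\in\mathcal A$ and $f(p)=f(p')$, their orbit closures meet by Proposition 6(1). Hence $\delta(p,p')=0$.

Conversely, suppose that $\delta(p,p')=0$. Since $h\ge0$, there are curves from $p$ to $p'$ with arbitrarily small action. Extend each at both ends by an orbit segment of duration at least $5$, making the total duration an integer. By (6.2) and Lemma 7, we obtain chains of arbitrarily small cost between the corresponding orbits in $\Lambda_1$. Proposition 6(2) gives $f(p)=f(p')$.

Each fibre of $f$ is nonempty, compact and invariant. It therefore contains a recurrent point, and so meets $\mathcal A$. Consequently $f$ induces a bijection $\bar{\mathcal A}\to\mathbb T^k$. The projection $\mathcal A\to\bar{\mathcal A}$ is a continuous surjection between compact metric spaces, hence a quotient map. The bijection is therefore continuous, and by compactness it is a homeomorphism.

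For the upper bound, let $L$ be any $C^\infty$ Tonelli Lagrangian. We follow [FFR, §3.1]. By [FFR, Theorem 1.2], the stationary orbits in the Aubry set give a subset of $\bar{\mathcal A}$ of Hausdorff dimension zero. All other orbits meet one of countably many transversal discs of dimension $n-1$, and $\delta$ vanishes along each orbit.

Ferry's lemma [FFR, Appendix A] states the following. If a map $\Psi$ from a subset of $\mathbb R^m$ to a metric space satisfies $\operatorname{dist}(\Psi x,\Psi y)\le C|x-y|^2$, then its image has zero $\mathcal H^{m/2}$ measure. By (1.1), we obtain $\mathcal H^{(n-1)/2}(\bar{\mathcal A})=0$, and hence $\mathcal H^{\lfloor n/2\rfloor}(\bar{\mathcal A})=0$.

A separable metric space with zero $\mathcal H^{m+1}$ measure has topological dimension at most $m$, by Szpilrajn's theorem [HW, Chapter VII]. This proves the bound. ∎

### Proof of the Corollary

Since $\bar{\mathcal A}$ is not a point, there are $p_0,p_1\in\mathcal A$ with $h(p_0,p_1)>0$. Let $u=h(p_0,\cdot)$. The triangle inequality, $h\ge0$ and (1.1) give
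$$|u(p')-u(p)|\le\delta(p,p')\le C\operatorname{dist}(p,p')^2\qquad(p\in\mathcal A,\ p'\in M).$$
Thus $du(p)=0$ and $0\in\partial_Pu(p)$. Also, $u$ induces a nonconstant continuous function on the compact connected space $\bar{\mathcal A}$. Its image is a nondegenerate interval. ∎

### Proof of Theorem B

Take $k=\lfloor n/2\rfloor-1$, $r=n-1$, $c_j'=0$ and $c_j\in\{0,1\}^r$. Write $\alpha=\alpha_1$. By (4.1),
$$\alpha^i=\sum_{j\ge1}\frac{c_j^i}{T^jN_1^i\cdots N_{j-1}^i}.$$
The coordinates can be chosen independently, each from an uncountable set. Choose them successively so that $1,\alpha^1,\dots,\alpha^{n-1}$ are rationally independent.

Use the winding variant (6.1). For $i\le k$, consider the closed form $\omega_i=dx_i/\Omega-\alpha^i\,dt$. We claim that every curve $\gamma:[0,N]\to\mathbb T^n$ satisfies
$$\Big|\int_\gamma\omega_i\Big|\le C+C\,\mathcal E(\gamma).\tag{7.1}$$

The unit interval $[m,m+1]$ contributes at most $C(1+\mathcal E_m)$. At most $\mathcal E(\gamma)/\eta_1$ of these intervals have $\mathcal E_m>\eta_1$. Removing them leaves at most $1+\mathcal E(\gamma)/\eta_1$ pieces. It therefore suffices to prove (7.1) under the hypotheses of Lemma 7.

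Under those hypotheses, $\gamma$ is close to an orbit between $\tau_m$ and $\tau_{m+1}$. By (6.1), the integral of $dx_i$ over this piece is $\Omega s_1^i(x^m)+x_i^{m+1}-x_i^m$. Hence
$$\int_\gamma\omega_i=S_1^i\big((x^m)\big)+O(1).$$
Proposition 4 and Lemma 7 now give (7.1).

Write tangent vectors as $v=(w,v_0)$, where $w$ is tangent to $\Sigma$ and $v_0=dt(v)$. Define the smooth Riemannian metric
$$g(v,v)=(1+\Theta^4)v_0^2+\|w-v_0Y\|^2 .$$
If $g(v,v)=1$, then
$$2(1-v_0)=(v_0-1)^2+\Theta^4v_0^2+\|w-v_0Y\|^2\ge c\big(\|v-X\|^2+\Theta^4\big)$$
for some $c>0$, because $Y$ and $\Theta$ are bounded.

Consider a closed curve of $g$-length $\ell$ in the homology class $(a,a_0)\in\mathbb Z^{n-1}\times\mathbb Z$. Parametrize it by arclength, and apply (6.2) and (7.1) to its long iterates. This gives $|a_i-\alpha^ia_0|\le C(\ell-a_0)$. By homogeneity and continuity, there is $c'>0$ such that
$$\|(a,a_0)\|_{\rm st}\ge a_0+c'\max_{i\le k}|a_i-\alpha^ia_0|\qquad\text{on }\mathbb R^n.$$

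Orbits in $\hat\Lambda$ have unit speed. By (5.1) and (6.1), their rotation vector is $(\alpha,1)$. So $\|(\alpha,1)\|_{\rm st}=1$. It follows that all the linear forms
$$a_0+\sum_{i\le k}\lambda_i(a_i-\alpha^ia_0),\qquad\sum_i|\lambda_i|\le c',$$
are subgradients of the stable norm at $(\alpha,1)$. They form a set of dimension $k\ge1$.

Finally, consider the time-periodic Lagrangian $\frac12\|w-Y(t,\cdot)\|^2+\Theta^4$ on $\Sigma$. The orbits in $\hat\Lambda$ give $\beta(\alpha)=0$. Averaging (7.1) over invariant measures gives $\beta(a)\ge c''\max_{i\le k}|a_i-\alpha^i|$ for some $c''>0$. Thus $\beta$ is not differentiable at the completely irrational class $\alpha$. ∎

### Proof of Theorem C

Work on $\mathbb T^n$, $n\ge4$, without winding. Take $k=r=1$ and $c_j'=0$. For $J\in\{3,4,\dots,\infty\}$, let $c_j=1$ if $j=J$ and $c_j=0$ otherwise. Call the resulting vector field $X^J$.

The functions $s_1$ and $\Theta$ do not depend on $J$. The function $\Phi_j^0$ depends on the parameters only through $s_{j+1}$. So (3.3) shows that $X^J\to X^\infty$ in $C^\infty$, provided that we use the same cutoffs for all $J$.

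Let $J<\infty$. A signal $-1$ at level $j$ can only be a carry caused by a signal $-1$ at level $j+1$. Along an orbit, the upper density of negative signals at level $j$ is thus at most $1/T$ times that at level $j+1$. Iterating shows that it is zero.

Consequently, any invariant probability measure $\mu$ on $\Lambda_1$ is supported in $\{s_1\ge0\}$. By (4.1) and (5.1), $\int s_1\,d\mu=\alpha_1>0$. Poincaré recurrence gives a recurrent point $p_J\in\hat\Lambda\cap\{t=0\}$ at which $s_1=1$ and whose orbit has no negative signal. Pass to a subsequence with $p_J\to p$.

Add to $\Theta_0$ a fixed smooth nonnegative function which, on $W^d\times\{0\}$, is positive exactly where $s_1=-1$. The new $\Theta$ still vanishes on the orbit of each $p_J$, and hence on the $X^\infty$-orbit of $p$.

**Claim.** For $X=X^\infty$ and small $\varepsilon>0$, there is no periodic curve $\gamma$ with $\gamma(0)=p$ and period $\theta\ge10$ such that
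$$\mathcal E_i(\gamma)\le\varepsilon\ \text{ for all }i,\qquad \mathcal E(\gamma|_{[0,N]})\le\varepsilon(1+N/\theta)\ \text{ for all }N.$$

Indeed, the chain given by Lemma 7 would have no negative signal, and it would have signal $1$ at least once per period. For $J=\infty$ we have $\alpha_1=0$. Proposition 4 would give
$$N/\theta-O(1)\le20T+C\varepsilon(1+N/\theta).$$
This is impossible for small $\varepsilon$ and large $N$.

*Part (1).* Let $L^J$ be the Lagrangian (6.3) for $X^J$. Then $L^J\to L^\infty$ in $C^\infty$ on compact sets, and $p_J\in\mathcal A(L^J)$. The Claim and (6.2) show that $p\notin\mathcal A(L^\infty)$.

*Part (2).* Add a coordinate $\zeta\in\mathbb R/\mathbb Z$ and put $\tilde X^J=X^J+b\,\partial_\zeta$. Here $b$ is a smooth function equal to $\Theta+\zeta^2$ for $|\zeta|\le1/4$, and equal to $-1$ near $\zeta=1/2$. The point $(p_J,0)$ is recurrent for $\tilde X^J$. Since the vector fields converge uniformly, these near-returns show that $(p,0)$ is chain recurrent for $\tilde X^\infty$.

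Suppose that $(p,0)$ lies in the projected Aubry set of $\frac12\|v-\tilde X^\infty\|^2$. Take a loop $(\gamma,\zeta)$ at this point, of duration $\theta\ge10$ and small action $\varepsilon'$, and extend it periodically. Put $e=\dot\zeta-b$.

Crossing $[\frac18,\frac14]$ or $[-\frac14,-\frac18]$ downwards costs a definite amount of action. So does crossing a neighbourhood of $\frac12$ upwards. A loop leaving $|\zeta|<1/4$ must make one of these crossings. For small $\varepsilon'$ we therefore have, at all times,
$$\dot\zeta=\Theta(\gamma)+\zeta^2+e .$$
Multiply by $\zeta^2$ and integrate over a period. The Cauchy–Schwarz inequality gives $\int\zeta^4\le\int e^2\le2\varepsilon'$.

Next, integrate $\Theta(\gamma)\le\dot\zeta-e$ against a nonnegative bump function equal to $1$ on $[i,i+1]$ and supported in $[i-1,i+2]$. Integration by parts gives
$$\Big(\int_i^{i+1}\Theta(\gamma)\Big)^4\le C\Big(\int_{i-1}^{i+2}(|\zeta|+|e|)\Big)^4\le C'\int_{i-1}^{i+2}(\zeta^4+e^2).$$
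Thus $\gamma$ satisfies the inequalities of the Claim with $\varepsilon=O(\varepsilon')$. This contradiction proves (2) on $\mathbb T^{n+1}$ for every $n\ge4$. ∎
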